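# Spectra of arbitrary composition operators on the Hardy and weighted Bergman spaces of the half-plane and the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schroderus found the spectra of the linear fractional composition operators on the Hardy and weighted Bergman Hilbert spaces of the half-plane. We determine the spectrum and the essential spectrum of every bounded composition operator on these spaces, with no univalence or boundary regularity assumed. The same proof works on the unit disc.

## 1. Introduction

Let $G$ be the upper half-plane $\mathbb H$ or the unit disc $\mathbb D$. Put $\delta(z)=\operatorname{Im}z$ on $\mathbb H$ and $\delta(z)=(1-|z|^2)/2$ on $\mathbb D$. Let $d$ be the distance of the hyperbolic metric $|dz|/\delta$, with open discs $D(z,r)$. For $\alpha>-1$, let $\mathcal A^2_\alpha(G)$ be the Bergman space with weight $\delta^\alpha$, and let $\mathcal A^2_{-1}(G)=H^2(G)$. Fix $\alpha\ge-1$ and put $\gamma=\alpha+2$.

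Let $\varphi$ be a nonconstant holomorphic self-map of $G$, with iterates $\varphi_n$. Write $\sigma$ and $\sigma_e$ for the spectrum and essential spectrum of $C_\varphi f=f\circ\varphi$ on $\mathcal A^2_\alpha(G)$.

On $\mathbb H$, the operator is bounded exactly when the angular limit $a=\lim_{z\to\infty}\varphi(z)/z$ is positive, which we assume. Its spectral radius is then $a^{-\gamma/2}$ [EJ, EW]. On $\mathbb D$, if the Denjoy–Wolff point $\xi$ lies on the circle, we put $a=\varphi'(\xi)\le1$.

### Previous results

On the half-plane, Matache [M] treated invertible and self-adjoint operators on $H^2$. Schroderus [S] found $\sigma$ and $\sigma_e$ for all affine symbols and all $\alpha\geq-1$. Chalendar and Partington [CP] studied affine symbols on Zen spaces, and remarked that little else is known. Gül [G] studied symbols $z+\psi(z)$ with $\psi$ bounded and quasicontinuous and $\operatorname{Im}\psi\geq\varepsilon>0$.

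On $H^2(\mathbb D)$, automorphisms are classical [CM2]. Other results depend on the type of the symbol.

* **Interior fixed point.** The spectrum is known for symbols analytic on the closed disc [K] and for univalent symbols [CM1]. In general, it is known to be the union of a connected set and the powers of $\varphi'(\xi)$ [GM].
* **The case $a<1$.** The spectrum is known to be a disc for non-inner symbols analytic on the closed disc [K, C, Ho]. Gao and Zhou [GZ] recently found the spectra of generators of regular hyperbolic semigroups on Bergman spaces.
* **The case $a=1$.** For symbols of zero hyperbolic step, Cowen [C, §6] conjectured that the spectrum is a region between two spirals. Bourdon [B] determined the spectra for the smooth class $\mathcal S(2)$ and found a counterexample, a disc together with a segment. Certain semigroup symbols are treated in [GG].

### The result

Put $\Delta(z)=d(z,\varphi(z))$. Counting preimages with multiplicity, define
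$$N_n(w)=\sum_{\varphi_n(z)=w}\Big(\frac{\delta(z)}{\delta(w)}\Big)^{\gamma},\qquad \rho=\lim_{n\to\infty}\Big(\sup_{\Delta(w)\ge1}N_n(w)\Big)^{1/2n}.$$
Write $B_r=\{\lambda:|\lambda|\le r\}$.

When $a=1$, regard $\varphi$ as a self-map of $\mathbb H$ with Denjoy–Wolff point $\infty$, conjugating if $G=\mathbb D$. Put $\psi(z)=\varphi(z)-z$ and
$$\Gamma=\Big\{\lim_j\frac{\psi(z_j)}{|\psi(z_j)|}\ :\ \frac{|\psi(z_j)|}{\operatorname{Im}z_j}\to0\Big\}.$$
The map has *zero hyperbolic step* if $\Delta\circ\varphi_n\to0$, and positive step otherwise. In the zero-step case, Baker and Pommerenke [BP] proved that
$$h=\lim_n\frac{\varphi_n-\varphi_n(i)}{\varphi_{n+1}(i)-\varphi_n(i)}$$
exists locally uniformly and satisfies $h\circ\varphi=h+1$. For any sufficiently small $t_0>0$, put
$$g(v)=\inf\{\operatorname{Re}h(z):\operatorname{Im}h(z)=v,\ \Delta(z)<t_0\}.$$
We show that $g$ is finite when $\rho<1$. Let $J$ be the set of limits of the slopes $(g(v')-g(v))/(v'-v)$ as $v'-v\to\infty$. Let $J_\pm$ be the set of such limits for which also $v,v'\to\pm\infty$.

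**Theorem.** *Suppose that $\varphi$ is not an automorphism.*

**(I)** *If $a\ne1$, then $\sigma=\sigma_e=B_{a^{-\gamma/2}}$.*

**(II)** *If $a=1$, then $\rho\le1$, the set $\Gamma$ is a closed arc or a point, and*
$$\sigma=B_\rho\cup\{e^{it\omega}:t\ge0,\ \omega\in\Gamma\}.$$
*If $\rho=1$, which always holds for positive hyperbolic step, then $\sigma=\sigma_e=B_1$. If $\rho<1$, then $\Gamma=\{(i-c)/|i-c|:c\in J\}$ and*
$$\sigma_e=B_\rho\cup\{e^{-t(1+ic)}:t\ge0,\ c\in J_+\cup J_-\}.$$

**(III)** *If $G=\mathbb D$ and $\xi\in\mathbb D$, then $\sigma_e=B_\rho$ and $\sigma=B_\rho\cup\{1\}\cup\{\varphi'(\xi)^n:n\ge1\}$.*

Automorphisms of $\mathbb H$ are covered by [S], so (I) and (II) complete the problem on the spaces of that paper. On the disc, the theorem removes the univalence and regularity hypotheses above. It also shows that Cowen's conjecture becomes true once a central disc is added.

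For $\varphi(z)=z+w_0$ with $\operatorname{Im}w_0>0$, we have $\rho=0$ and $\Gamma=\{w_0/|w_0|\}$, which recovers the spiral of [S].

The equality $\sigma=\sigma_e$ of [S] fails for general symbols. Take $\varphi(z)=i((-iz)^\theta+1)^{1/\theta}$ with $0<\theta<2$ and $\theta\neq1$. Here $\Delta\circ\varphi_n\to0$ uniformly, so $\rho=0$. Also $h=(-iz)^\theta-1$ and $g(v)=|v|\cot(\theta\pi/2)+O(1)$. Thus $\sigma$ is the closure of $\{e^{-\zeta}:|\arg\zeta|\le|1-\theta|\pi/2\}$, whereas $\sigma_e$ is the closure of the two extreme spirals.

The proof draws on Shapiro's counting-function method [Sh], and on the ideas of limit operators [RRS] and exponential dichotomy [CL]. Classical facts on iteration and angular derivatives are in [CM2]. From now on $\varphi$ is not an automorphism.

## 2. Counting functions

Let $d\nu=\delta^\gamma dA$ and $\mathcal L=L^2(G,\nu)$, and let $\mathcal B$ be the holomorphic part of $\mathcal L$. Differentiation maps $\mathcal A^2_\alpha(\mathbb H)$ isomorphically onto $\mathcal B$, by the Paley–Wiener theorem. The same holds for $\mathcal A^2_\alpha(\mathbb D)/\mathbb C$, by Taylor coefficients. It turns $C_\varphi$ into
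$$Wu=\varphi'\cdot(u\circ\varphi).$$
So $C_\varphi$ and $W$ have the same essential spectrum, and the same spectrum apart from the eigenvalue $1$ on the disc. Spectra and adjoints refer to $\mathcal B$, but we also apply $W$ to measurable functions. Changing variables gives
$$\|W^nu\|^2=\int|u|^2N_n\,d\nu.\tag{1}$$

The function $\log\delta$ is $1$-Lipschitz for $d$, and
$$\sinh\frac{d(z,w)}2=\frac{|z-w|}{2\sqrt{\delta(z)\delta(w)}}.\tag{2}$$
Let $e_z$ be the normalized reproducing kernel of $\mathcal B$. Then $\langle e_z,e_w\rangle\to0$ as $d(z,w)\to\infty$. The vector $W^{*n}e_z$ is a multiple of $e_{\varphi_n(z)}$, and
$$\|W^{*n}e_z\|=|\varphi_n'(z)|\Big(\frac{\delta(z)}{\delta(\varphi_n z)}\Big)^{1+\gamma/2}\le\Big(\frac{\delta(z)}{\delta(\varphi_n z)}\Big)^{\gamma/2}.\tag{3}$$

Fix $o\in G$ and automorphisms $A_z$ with $A_z(z)=o$. The operator $T_zu=(A_z')^{1+\gamma/2}\,u\circ A_z$ is unitary on $\mathcal L$ and on $\mathcal B$. It maps $e_o$ to a unimodular multiple of $e_z$, and $T_z\to0$ weakly as $z$ leaves compact sets.

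**Lemma 1.** *(a) $N_1$ is bounded, and on $\mathbb H$ we have $N_n\le a^{-n\gamma}$. Hence $W$ is bounded on $\mathcal L$, and $\delta\le C\,\delta\circ\varphi$.*

*(b) For each $\eta>0$ there is $C_\eta$, independent of $n$ and $w$, such that*
$$N_n(w)\le C_\eta\|W^nf\|^2$$
*whenever $f\in\mathcal B$, $\|f\|\le1$ and $\|1_{D(w,2)}f\|\ge\eta$. If $G=\mathbb D$, we assume here that $d(w,\varphi_n(0))\ge2$.*

*Proof.* Let $\mathfrak g_p$ be the Green function with pole $p$. On $\mathbb H$ we have $\frac T2\mathfrak g_{iT}\to\delta$ as $T\to\infty$, and $T\mathfrak g_{iT}\le C\delta$ outside $D(iT,1)$. On $\mathbb D$ we have $\delta\le C_p\mathfrak g_p$, and $\mathfrak g_0\asymp\delta$ outside $D(0,1)$.

(a) Use $\gamma\geq1$ and Littlewood's inequality $\sum_{\varphi_n(z)=w}\mathfrak g_p(z)\le\mathfrak g_{\varphi_n(p)}(w)$. On $\mathbb D$ take two poles with distinct images. On $\mathbb H$ take $p=iT$ and let $T\to\infty$.

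(b) Away from $\varphi_n(p)$, the function $\sum_{\varphi_n(z)=w}\mathfrak g_p(z)^\gamma$ satisfies the sub-mean value inequality. Indeed, it is the increasing limit of the subharmonic functions $\sum(\mathfrak g_p(z)-\varepsilon)_+^\gamma$. Take $p=0$, or $p=iT$ with $T\to\infty$. It follows that $N_n(w)$ is at most a fixed multiple of the mean of $N_n$ over $\partial D(w,t)$, for $0<t\le1$. Writing $f=T_wf_0$, we get from (1)
$$N_n(w)\int_0^1\min_{\partial D(o,t)}|f_0|^2\;t\,dt\le C\|W^nf\|^2.$$
The permitted functions $f_0$ form a compact family under locally uniform convergence. The integral is continuous and positive on this family. ∎

Put $\Delta_q(z)=d(z,\varphi_q(z))$. Then $\Delta_q\circ\varphi\le\Delta_q$ and $\Delta_{kq}\le k\Delta_q$. Call a sequence $(z_j)$ **wandering** if $\Delta_q(z_j)\to\infty$ for every $q\ge1$. Such a sequence leaves every compact set. Any set on which every $\Delta_q$ is unbounded contains one: choose $\Delta_{j!}(z_j)\ge j\cdot j!$.

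The sequence $\sup_{\Delta_q\ge t}N_n$ is submultiplicative in $n$. So its $2n$-th roots converge to their infimum, which we call $\rho_q(t)$.

**Lemma 2.** *We have $\rho_q(t)=\rho$ for all $q\ge1$ and $t>0$. Consequently, if $\rho>0$, then for each $n$ the set $\{N_n\ge\rho^{2n}/2\}$ contains a wandering sequence.*

*Proof. Independence of $t$.* Replacing $\varphi$ by $\varphi_q$, assume $q=1$. For an interval $I$, let $S_n(I)$ be the supremum over $w$ of the sum defining $N_n(w)$, restricted to terms with $\Delta(z),\Delta(w)\in I$. This is submultiplicative. Put $s(I)=\inf_nS_n(I)^{1/n}$.

Split $I$ into a lower interval $I'$ and an upper interval $I''$. Since $\Delta$ is nonincreasing along orbits,
$$S_n(I)\le S_n(I')+S_n(I'')+\|N_1\|_\infty\sum_{k+l=n-1}S_k(I')S_l(I'').$$
Hence $s(I)=\max(s(I'),s(I''))$. It therefore suffices to prove $s:=s([t,M])\le s([M,\infty))$ for $0<t<M$. Assume $s>0$. Bisection gives intervals $I_j\subset[t,M]$ shrinking to a point $t_*$, with $s(I_j)=s$.

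Fix $n\geq1$, and call $z$ *$j$-admissible* if $\Delta(z),\Delta(\varphi_nz)\in I_j$. If $z_j$ is $j$-admissible, a subsequence of $A_{z_j}\varphi A_{z_j}^{-1}$ converges to a self-map $\chi$ with
$$d(o,\chi(o))=d(\chi(o),\chi_2(o))=t_*>0.$$
By the Schwarz–Pick lemma, $\chi$ is an automorphism.

Two admissible points with the same image under $\varphi_n$ are within distance $2nM$. So, by this convergence, for large $j$ every point has at most one admissible preimage, counting multiplicity. We can therefore choose $z_j$ with $(\delta(z_j)/\delta(\varphi_nz_j))^\gamma\ge s^n/2$.

The automorphisms moving $o$ by $t_*$ form a compact set, and each has unbounded displacement. So there is $L$, independent of $n$, such that $d(p,\chi(p))>M$ for some $p\in D(o,L)$. For $p_j=A_{z_j}^{-1}(p)$ we have $\Delta(\varphi_np_j)\to d(p,\chi(p))>M$. Hence $S_n([M,\infty))\ge e^{-2\gamma L}s^n/2$, as required.

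*Independence of $q$.* Since $\Delta_q\le q\Delta$, it suffices to show that $\Delta_q(z)\to0$ implies $\Delta(z)\to0$.

If $\varphi$ fixes $\xi\in G$, then $\Delta_q(z)\ge d(z,\xi)-d(\varphi_qz,\xi)$. The right side is positive for $z\neq\xi$ and nondecreasing along geodesic rays from $\xi$. So $\Delta_q(z)\to0$ forces $z\to\xi$.

Otherwise conjugate to $\mathbb H$ with $\xi=\infty$. Then $\psi=\varphi-z$ has no zeros and $\operatorname{Im}\psi\ge0$. The Schwarz–Pick lemma gives
$$|\psi(z)-\psi(w)|^2\le|z-w|^2\,\frac{\operatorname{Im}\psi(z)}{\operatorname{Im}z}\,\frac{\operatorname{Im}\psi(w)}{\operatorname{Im}w}.\tag{4}$$
If $\Delta_q(z)\to0$, then $\operatorname{Im}\psi(\varphi_kz)/\operatorname{Im}\varphi_kz\to0$ for $k<q$. Applying (4) to consecutive iterates gives $\psi(\varphi_kz)/\psi(z)\to1$ for $k<q$. Thus $\varphi_q(z)-z=(q+o(1))\psi(z)$, and $\Delta(z)\to0$. ∎

## 3. The central disc

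**Proposition 3.** *If $0<|\lambda|<\rho$, then $W-\lambda$ is not Fredholm.*

Suppose otherwise. Put $V=W/\lambda$, let $R$ be an inverse of $V-1$ on $\mathcal B$ modulo compact operators, and put $K=\|R\|$. Below, $\|V\|$ is the norm on $\mathcal L$.

### 3.1. A dichotomy along wandering sequences

Let $(z_j)$ be wandering, and write $T_j=T_{z_j}$. Pass to a subsequence such that, for each $n\geq0$, the functions $|\lambda|^{-2n}N_n\circ A_{z_j}^{-1}$ converge weak-star in $L^\infty$ to some $P_n$. Define
$$[u]_n^2=\int|u|^2P_n\,d\nu=\lim_j\|V^nT_ju\|^2,\qquad Y=\Big\{f\in\mathcal B:\sum_n[f]_n^2<\infty\Big\}.$$

For fixed $r$, put $D=D(o,r)$ and $E_{j,k}=\varphi_k^{-1}(D(z_j,r))$. Since the sequence is wandering, $E_{j,k}\cap E_{j,n}=\emptyset$ for fixed $k\ne n$ and large $j$. Approximating $u\in\mathcal L$ by compactly supported functions, we obtain
$$\|1_{E_{j,k}}V^nT_ju\|\to0,\qquad\langle V^kT_ju,V^nT_ju\rangle\to0\qquad(k\ne n).\tag{5}$$

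We will use the following observation twice.

$(*)$ *Let $F_j\in\mathcal B$ be bounded, with $T_j^{-1}F_j\to F$ weakly, and let $f\in\mathcal B$. Suppose that for some $k_0$, all $k\geq k_0$ and all $r$,*
$$\|1_{E_{j,k}}(V^kF_j-F_j-V^kT_jf)\|\to0.$$
*Then $F-f\in Y$.*

Indeed, weak convergence in $\mathcal B$ is locally uniform, so $[1_D(F-f)]_k=\lim_j\|1_{E_{j,k}}F_j\|$. By disjointness, the squares of these numbers have sum at most $\sup_j\|F_j\|^2$. Now let $r\to\infty$.

**Lemma 4.** *Either $Y=\{0\}$ or $Y=\mathcal B$. Moreover,*
$$\sum_n[f]_n^2\le K^2\|f\|^2\quad(f\in Y),\qquad\operatorname{dist}(f,Y)\le K[f]_n\quad(f\in\mathcal B,\ n\ge1).\tag{6}$$

*Proof.* The vectors $\sum_{k<n}V^kT_jf$ tend weakly to zero, and $V-1$ maps them to $V^nT_jf-T_jf$. By (5),
$$\sum_{k<n}[f]_k^2\le K^2(\|f\|^2+[f]_n^2).$$
This gives the first inequality. By Fatou's lemma, $Y$ is closed.

Next put $F_j=RV^nT_jf$. Then
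$$V^kF_j-F_j=\sum_{l=n}^{n+k-1}V^lT_jf+o(1).$$
By (5), observation $(*)$ applies with $k_0=n$ to any weak limit $F$ of a subsequence of $T_j^{-1}F_j$. Since $\|F\|\le K[f]_n$, the second inequality follows.

Suppose $Y\ne\{0\}$. Fix $p\in G$ and a conformal map $b$ of $G$ onto $\mathbb D$ with $b(p)=0$. We have $bY\subset Y$. The order of vanishing at $p$ shows that $bY$ is not dense in $Y$. Choose a unit vector $f\in Y$ orthogonal to $bY$, and put
$$\eta=\|1_{D(p,1)}f\|,\qquad f_1=(f-\langle f,e_p\rangle e_p)/b.$$
With constants independent of $p$, we have $|\langle f,e_p\rangle|\le C\eta$ and $\|1_{D(p,1)}f_1\|\le C\eta$. Outside $D(p,1)$, $|b|$ is bounded below. So $[f_1]_n\le C([f]_n+\|V\|^n\eta)$, and (6) gives
$$1=\operatorname{dist}(f,bY)\le C\eta+\operatorname{dist}(f_1,Y)\le C\eta+CK([f]_n+\|V\|^n\eta).$$
For any $L\in\mathbb N$, some $1\le n\le L$ has $[f]_n\le K/\sqrt L$. Fixing $L$ large, we conclude that $\eta\ge\eta_0>0$, with $\eta_0$ independent of $p$.

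Apply Lemma 1(b) to $T_jf$ and pass to the limit. This gives $P_n\le C_{\eta_0}[f]_n^2$ almost everywhere on $D(p,1)$. Hence $\sum_nP_n\le C_{\eta_0}K^2$ there. As $p$ was arbitrary, $Y=\mathcal B$. ∎

Fix an integer $n_*>3K^4$ and define the open set
$$\mathcal O=\Big\{z\in G:\sum_{n=1}^{n_*}\|V^ne_z\|^2>2K^2\Big\}.$$

**Lemma 5.** *Let $(z_j)$ be wandering.*

*(a) For large $j$, $z_j\notin\partial\mathcal O$.*

*(b) If $\sum_n\liminf_j\|V^ne_{z_j}\|^2>K^2$, then $z_j\in\mathcal O$ for large $j$.*

*(c) Suppose $z_j\in\mathcal O$. If $(p_j)$ leaves compact sets and $d(\varphi_l(p_j),z_j)\to\infty$ for all $l\ge1$, then for each $k\geq1$,*
$$\langle V^kRe_{p_j},e_{z_j}\rangle=\sum_{l=0}^{k-1}\langle V^le_{p_j},e_{z_j}\rangle+o(1).\tag{7}$$
*In particular,*
$$\limsup_j\Big(\frac{\delta(\varphi_kz_j)}{\delta(z_j)}\Big)^{\gamma/2}\le K|\lambda|^{-k}.\tag{8}$$

*Proof.* It suffices to argue along subsequences as above. By (6), the sum defining $\mathcal O$ has limit at most $K^2$ if $Y=\mathcal B$. If $Y=\{0\}$, its limit is at least $n_*/K^2>3K^2$. This proves (a). Under the hypothesis of (b), (6) excludes $Y=\mathcal B$, so (b) follows.

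In (c) we have $Y=\{0\}$. For $F_j=Re_{p_j}$,
$$V^kF_j-F_j=\sum_{l<k}V^le_{p_j}+o(1).$$
For $l<k$, the distance from $p_j$ to $E_{j,k-l}$ tends to infinity. Thus $1_{E_{j,k}}V^le_{p_j}=V^l(1_{E_{j,k-l}}e_{p_j})\to0$. By $(*)$ with $f=0$, we get $T_j^{-1}F_j\to0$ weakly. So $\langle F_j,e_{z_j}\rangle\to0$, which proves (7).

For $p_j=z_j$, the right side of (7) tends to $1$. Now (3) gives (8). ∎

### 3.2. Proof of Proposition 3

We show that $\mathcal O$ spreads along the boundary until it forces $\varphi$ to be an automorphism.

**Step 1: spreading.** By Lemma 5(a), some $\Delta_Q$ is bounded on $G\cap\partial\mathcal O$. Put $\Phi=\varphi_Q$. Then, for some $M$,
$$|\Phi(z)-z|\le M\delta(z)\qquad(z\in G\cap\partial\mathcal O).\tag{9}$$

The ratio $\delta\circ\Phi/\delta$ is bounded on $\mathcal O$. Indeed, by (8), a sequence in $\mathcal O$ on which it tends to infinity is not wandering. So some $\Delta_q$, and hence $\Delta_{qQ}$, is bounded on a subsequence. On that subsequence, Lemma 1(a) gives $\delta\circ\Phi\le C\,\delta\circ\varphi_{qQ}\le C'\delta$, a contradiction. By the Schwarz–Pick lemma, $\Phi'$ is also bounded on $\mathcal O$.

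Consequently, for a small fixed $\varepsilon>0$:
$$\begin{gathered}\text{if }z\in\mathcal O\text{ and }\delta(z)\le\varepsilon|\Phi(z)-z|,\\ \text{then }\{z'\in G:|z'-z|<\varepsilon|\Phi(z)-z|\}\subset\mathcal O.\end{gathered}\tag{10}$$
To see this, follow a segment from $z$ within that Euclidean disc. At a first exit point $z'$ from $\mathcal O$, we would have $|\Phi(z')-z'|\ge\frac12|\Phi(z)-z|$ and $\delta(z')\le2\varepsilon|\Phi(z)-z|$. This contradicts (9).

Let $\Lambda$ be the set of finite points of $\partial G$ having a neighbourhood whose intersection with $G$ lies in $\mathcal O$. By reflection, $\Phi$ extends analytically across $\Lambda$. It maps $\Lambda$ into $\partial G$ with nonzero derivative, preserving orientation.

If $(z_j)\subset\mathcal O$ is wandering, then $|\Phi(z_j)-z_j|/\delta(z_j)\to\infty$ by (2) and Lemma 1(a). So by (10), *the boundary point nearest to $z_j$ lies in $\Lambda$ for large $j$.* Such a sequence exists: take $n$ large in Lemma 2, and use $|\lambda|<\rho$ with Lemmas 1(b) and 5(b). Hence $\Lambda\ne\emptyset$.

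**Step 2: $\Phi$ is injective on $\Lambda$.** At almost every $x\in\partial G$, each $\varphi_q$ has an angular limit different from $x$, by boundary uniqueness. Sequences approaching such a point along the normal are wandering. By a diagonal argument, every point of $\partial G$ is the limit of a wandering sequence.

Suppose that $x\ne x'$ in $\Lambda$ have the same image. Take a wandering sequence $w_j\to\Phi(x)$, with preimages $z_j\to x$ and $z_j'\to x'$. Both preimage sequences are wandering and eventually lie in $\mathcal O$. We have $d(z_j,z_j')\to\infty$. For $l\geq1$, both $d(\varphi_lz_j,z_j')$ and $d(\varphi_lz_j',z_j)$ are at least $\Delta_l(w_j)$. So (7) gives
$$\langle Re_{z_j},V^{*Q}e_{z_j}\rangle\to1,\qquad\langle Re_{z_j},V^{*Q}e_{z_j'}\rangle\to0.$$
But by (3), $V^{*Q}e_{z_j}$ and $V^{*Q}e_{z_j'}$ are multiples of $e_{w_j}$ whose norms have finite positive limits. This is a contradiction.

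**Step 3: the components of $\Lambda$.** Regard $\partial G$ as a circle, including $\infty$ if $G=\mathbb H$. Let $I$ be a component of $\Lambda$.

By (10), if $x'\in\Lambda$, then every boundary point at distance less than $\varepsilon|\Phi(x')-x'|$ from $x'$ lies in $\Lambda$. So if $x$ is a finite endpoint of $I$, then $\Phi(x')\to x$ as $x'\to x$ in $I$. Since $\delta\circ\Phi/\delta$ is bounded on $\mathcal O$, the Julia–Carathéodory theorem shows that $x$ is a boundary fixed point with finite angular derivative. The same conclusions hold at an endpoint $\infty$, since $a>0$ and $\Phi'\ge a^Q$ on $I$. By Step 2, $\Phi(I)=I$.

The set $\partial G\setminus\Lambda$ has at least three points. If it were empty, $\Phi$ would be a Blaschke product of degree one. If it had one or two points, map $G$ onto $\mathbb H$, sending one of them to $\infty$. Then $\Phi$ is analytic and real on $\mathbb R$, except possibly at one point where it has a finite angular limit. Its Nevanlinna measure therefore vanishes, so it is real affine. In each case $\varphi$ would be an automorphism.

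Next, $\overline I$ contains the Denjoy–Wolff point $\xi$. Choose half-plane coordinates in which $\overline I$ is a compact interval. Then $\Phi$ is an increasing homeomorphism of $\overline I$, and is not the identity. A nonconstant orbit converges monotonically to a fixed point $x_*$. By the mean value theorem, $\Phi'<1$ at points of $I$ tending to $x_*$. By Julia's lemma, the angular derivative at $x_*$ is at most $1$. Hence $x_*=\xi$.

Thus $\Lambda$ has at most two components and $\overline\Lambda$ is connected. Since $\Lambda$ omits at least three points, $\overline\Lambda$ is a proper closed arc. It has an endpoint $x\ne\xi$.

**Step 4: crossing $x$.** Let $\kappa$ be the angular limit of $\delta\circ\Phi/\delta$ at $x$. We claim that
$$|\lambda|^Q\le\kappa^{-\gamma/2}.\tag{11}$$
If $x=\infty$, then $\kappa=a^Q$, and (11) follows from $|\lambda|<\rho\le a^{-\gamma/2}$. If $x$ is finite, a diagonal argument gives a wandering sequence in $\mathcal O$ tending to $x$. By the Julia–Carathéodory theorem, $\liminf_{z\to x}\delta(\Phi_kz)/\delta(z)=\kappa^k$. So (8) gives $\kappa^{k\gamma/2}\le K|\lambda|^{-kQ}$ for all $k$, which proves (11).

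Choose half-plane coordinates with $x=0$, keeping the original function $\delta$. The angular derivative $\beta$ of $\Phi$ at $0$ exceeds $1$, because $x\neq\xi$. Fix $\theta\in(0,\pi)$ and $k\geq1$, and let $z=te^{i\theta}$ and $p=\beta^{-k}z$. As $t\to0$,
$$\Delta_{kQ}(z)\to d(e^{i\theta},\beta^ke^{i\theta}),\qquad d(\Phi_kp,z)\to0,\qquad\frac{\delta(\Phi_kp)}{\delta(p)}\to\kappa^k.$$

Let $\theta_j$ tend to $0$ or $\pi$, whichever is the side away from $\overline\Lambda$. Then let $t_j\to0$ sufficiently fast. The sequence $z_j=t_je^{i\theta_j}$ is wandering. By Lemma 1(b) and (11), there is $c_0>0$ such that for every $k$,
$$\liminf_j\|V^{kQ}e_{z_j}\|^2\ge c_0|\lambda|^{-2kQ}\kappa^{-k\gamma}\ge c_0.$$
By Lemma 5(b), $z_j\in\mathcal O$ for large $j$. By Step 1, the nearest boundary points lie in $\Lambda$. But they approach $x$ from outside $\overline\Lambda$. This contradiction proves Proposition 3. ∎

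## 4. Proof of (I), of (III), and of (II) when $\rho=1$

Suppose $a$ is defined. As $z$ approaches the corresponding boundary fixed point along the normal, $\Delta(\varphi_nz)\to|\log a|$ and $\delta(\varphi_nz)/\delta(z)\to a^n$. Since $d(z,\varphi_nz)\le2d(z,z')+n\Delta(z')$ for all $z'$, it follows that
$$\limsup_n d(z,\varphi_nz)/n\le|\log a|\qquad(z\in G).\tag{12}$$
On $\mathbb D$, combine this with the standard bound $\|C_{\varphi_n}\|\le e^{\gamma d(0,\varphi_n(0))/2}$. Thus on both domains the spectral radius is at most $a^{-\gamma/2}$. By Proposition 3, $\rho\le a^{-\gamma/2}$.

If $a\ne1$, the limits above and Lemma 2, with $t<|\log a|$, give $\rho\ge a^{-\gamma/2}$. Proposition 3 now proves (I). If $a=\rho=1$, it gives $\sigma=\sigma_e=B_1$. This agrees with (II), because $\operatorname{Im}\omega\geq0$ on $\Gamma$.

In (III), the proof of Lemma 2 shows that $\{\Delta<t\}$ is relatively compact for small $t$. So multiplication by its indicator is compact from $\mathcal B$ to $\mathcal L$. By (1) and Lemma 2, the essential spectral radius is at most $\rho$. Proposition 3 gives $\sigma_e=B_\rho$.

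Spectral points outside $B_\rho$ are then eigenvalues. By Koenigs' theorem they belong to $\{1,\varphi'(\xi),\varphi'(\xi)^2,\dots\}$. Conversely, these numbers lie in $\sigma$, since they are the diagonal entries of the triangular action of $C_\varphi$ on finite Taylor jets at $\xi$. This proves (III).

## 5. The remaining parabolic case

Let $a=1$, and work on $\mathbb H$ with $y=\operatorname{Im}z$. If $G=\mathbb D$, transport $u\in\mathcal L$ as the form $u\,dz$ by a Cayley map sending $\xi$ to $\infty$. The formula for $W$ is unchanged, and $\delta$ becomes $2y/|z+i|^2$.

Put $m=|\psi|/y$, so that $m\to0$ if and only if $\Delta\to0$. By (4), $|\psi'|\le m$. Hence $\log m$ is $2$-Lipschitz for $d$ and nonincreasing in $y$. Also $m\to0$ as $z\to\infty$ nontangentially. Thus every set $\{m<\varepsilon\}$ is nonempty and connected, so $\Gamma$ is a closed arc or a point.

From now on assume $\rho<1$.

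### 5.1. The model domain

Choose $0<t_0<\log2$ with $e^{-\gamma t_0}>\rho^2$, and put $U=\{\Delta<t_0\}$. Then $\varphi(U)\subset U$. Since $N_n(\varphi_nz)\ge e^{-\gamma d(z,\varphi_nz)}$, Lemma 2 and (12) give
$$\Delta\circ\varphi_n\to0\quad\text{pointwise on }\mathbb H\text{ and uniformly on }U.\tag{13}$$
In particular, $\varphi$ has zero hyperbolic step, and $h$ is defined.

By (4), $\varphi$ is injective on $U$. So are its iterates and, by Hurwitz's theorem, so is $h$. Put $\Omega=h(U)$, $H=(h|_U)^{-1}$ and $\Omega_n=\Omega+n$.

When $m(z)$ is small, $D(z,1)\subset U$. Koebe's theorems and the identity $h(z+\psi(z))-h(z)=1$ then give, as $m(z)\to0$,
$$h'(z)\psi(z)\to1,\qquad\operatorname{dist}(h(z),\mathbb C\setminus\Omega)\ge c_0\,y|h'(z)|\to\infty.\tag{14}$$

By (13), there is $n_0\geq1$ such that every $z\in\varphi_{n_0}(U)$ has $D(z,1)\subset U$ and $\operatorname{dist}(h(z),\mathbb C\setminus\Omega)>1$. Hence $g(v')\le g(v)+n_0$ for $|v-v'|\le1$. With $\ell(w)=\operatorname{Re}w-g(\operatorname{Im}w)$, we also get
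$$\{\ell>n_0\}\subset\Omega\subset\{\ell\ge0\}.\tag{15}$$
By Liouville's theorem $\Omega\ne\mathbb C$, so $g$ is finite everywhere. It is at bounded distance from a smooth Lipschitz function. Consequently $J$ and $J_\pm$ are nonempty compact intervals.

On $\{\ell\ge4n_0\}$ we have $\operatorname{dist}(w,\partial\Omega)\asymp\ell(w)$. The Schwarz–Pick lemma gives $|H'|/\operatorname{Im}H\le C/\ell$ there. Join two points $w,w'$ of this set by moving both to the right by $C(1+|w-w'|)$ and then using a segment. This gives $d(Hw,Hw')\le C\log(2+|w-w'|)$. So the weight $\varpi=(\delta\circ H)^\gamma$ satisfies
$$\varpi(w)\le C(2+|w-w'|)^C\varpi(w')\qquad(\ell(w),\ell(w')\ge4n_0).\tag{16}$$

Let $\mathcal K$ be the set of $\zeta\in\mathbb C$ for which there is $n$ with $\Omega_n+t\zeta\subset\Omega$ for all $t\ge0$. By (15), this means that $g(v+t\operatorname{Im}\zeta)-g(v)-t\operatorname{Re}\zeta$ is bounded above for $v\in\mathbb R$ and $t\geq0$. Therefore
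$$\{\zeta:\operatorname{Re}\zeta>c\operatorname{Im}\zeta\ \ \forall c\in J\}\subset\mathcal K\subset\{\zeta:\operatorname{Re}\zeta\ge c\operatorname{Im}\zeta\ \ \forall c\in J\}.\tag{17}$$

**Lemma 6.** $\Gamma=\{(i-c)/|i-c|:c\in J\}$.

*Proof.* Note that $\operatorname{Im}(\zeta(i-c))=\operatorname{Re}\zeta-c\operatorname{Im}\zeta$. By (17), connectedness of $\Gamma$ and duality of plane convex cones, it suffices to prove the following two statements.

*(i) If $\zeta\in\mathcal K$ and $\omega\in\Gamma$, then $\operatorname{Im}(\zeta\omega)\ge0$.*

Let $z_j=x_j+iy_j$ be a sequence defining $\omega$. Put $m_j=m(z_j)$ and $L_j(z)=x_j+y_jz$. A subsequence of $\psi\circ L_j/|\psi(z_j)|$ converges to a zero-free function $\Psi$ with $\operatorname{Im}\Psi\ge0$ and $\Psi(i)=\omega$. By (14), the functions $h_j=m_j(h\circ L_j-h(z_j))$ converge to a primitive of $1/\Psi$.

The $h_j$ are injective on the sets $L_j^{-1}(U)$, which eventually contain any compact subset of $\mathbb H$. For a fixed large $n$ and all $t\geq0$, the map $h_j^{-1}(h_j+nm_j+t\zeta)$ sends $L_j^{-1}(U)$ into itself. Near any given point, and for small $t$, these maps converge to the flow $\phi^t$ of the vector field $\zeta\Psi$.

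The Schwarz–Pick lemma gives $|(\phi^t)'|\le\operatorname{Im}\phi^t/y$. Differentiating at $t=0$ yields $\operatorname{Re}(\zeta\Psi')\le\operatorname{Im}(\zeta\Psi)/y$. So $\operatorname{Im}(\zeta\Psi)/y$ is nonincreasing in $y$. Hence
$$\operatorname{Im}(\zeta\Psi)\ge\beta y\operatorname{Re}\zeta,$$
where $\beta\ge0$ is the angular limit of $\Psi(z)/z$ at $\infty$.

By (17), we may apply this with $e^{\pm i\varepsilon}$ in place of $\zeta$, for small $\varepsilon>0$. Thus $\varepsilon\le\arg\Psi\le\pi-\varepsilon$, which forces $\beta=0$. Evaluating at $i$ proves (i).

*(ii) If $\operatorname{Im}(\zeta\omega)>0$ for all $\omega\in\Gamma$, then $\zeta\in\mathcal K$.*

By (14), $F=\zeta/h'$ maps some set $\{m<\varepsilon\}\subset U$ into a sector $\{|\arg w-\pi/2|<\theta\pi/2\}$ with $\theta<1$. The hyperbolic density of this sector is at least $1/(\theta\operatorname{Im}w)$. When $m(z)$ is small enough, $\{m<\varepsilon\}$ contains $D(z,r)$ with $\tanh(r/2)\ge\theta$. The Schwarz–Pick lemma then gives $|F'(z)|\le\operatorname{Im}F(z)/y$.

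Along a solution of $\dot z=F(z)$ we therefore have, as long as $m$ is small,
$$\frac d{dt}\log\frac{|F|}y=\operatorname{Re}F'-\frac{\operatorname{Im}F}y\le0.$$
Since $|F|/y\sim|\zeta|m$, a trajectory starting where $m$ is sufficiently small stays where $m$ is small. It has bounded hyperbolic speed, so it exists in $U$ for all $t\ge0$. Along it, $h$ increases by $t\zeta$. Now (13) gives $\zeta\in\mathcal K$. ∎

### 5.2. Reduction to a translation

For a function $u$ on $\mathbb H$, put $\tilde u=(u\circ H)H'$. Then $\widetilde{Wu}(w)=\tilde u(w+1)$. For $n\ge4n_0$, let $U_n=H(\Omega_n)$, and let $Z_n$ be the holomorphic part of $L^2(\Omega_n,\varpi\,dA)$. The norm of $\tilde u$ in this $L^2$ space equals $\|1_{U_n}u\|$.

**Lemma 7.** *Let $|\lambda|>\rho$ and $n\geq4n_0$.*

*(a) If measurable functions satisfy $|\lambda u|\le|Wu|+|f|$, then $\|u\|\le C(\|1_{U_n}u\|+\|f\|)$.*

*(b) If $f\in\mathcal B$ and $F\in Z_n$ satisfy $F(w+1)-\lambda F(w)=\tilde f(w)$, then $F=\tilde u$ for some $u\in\mathcal B$ with $(W-\lambda)u=f$.*

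*Proof.* By (14), $U_n$ contains some set $\{\Delta<t\}$ with $t>0$. So by (1) and Lemma 2, the positive operator $Su=1_{\mathbb H\setminus U_n}|\varphi'|\,u\circ\varphi$ has spectral radius at most $\rho$ on $\mathcal L$. Every orbit enters $U_n$, by (13). Iterating the hypothesis of (a) therefore gives, pointwise,
$$|u|\le\sum_{k\ge0}|\lambda|^{-k}S^k\big(1_{U_n}|u|+|f/\lambda|\big).$$
This proves (a).

For (b), define $u=(F\circ h)h'$ on $U_n$. Extend it successively to the increasing sets $\varphi_k^{-1}(U_n)$ by $u=(Wu-f)/\lambda$. Then apply (a). ∎

**Lemma 8.** $\sigma(W)\subset B_\rho\cup\{e^{-t(1+ic)}:t\ge0,\ c\in J\}$.

*Proof.* Whenever $\Omega+\zeta\subset\Omega$, let $S_\zeta F=F(\cdot+\zeta)$ on $Z_{4n_0}$. By (16), $\|S_\zeta\|\le C(2+|\zeta|)^C$. The family is holomorphic in $\zeta$ on the interior of this parameter set. That interior contains any given compact set after translation by a large integer.

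Let $\lambda\in\sigma(W)$ with $|\lambda|>\rho$. By Lemma 7(b) and the injectivity of $f\mapsto\tilde f$, we have $\lambda\in\sigma(S_1)$. Take a maximal commutative algebra of operators containing all the $S_\zeta$, and a character $\chi$ of it with $\chi(S_1)=\lambda$.

The expression $\lambda^{-k}\chi(S_{k+\zeta})$ is independent of the large integer $k$. It is an entire, multiplicative function of $\zeta$. So it equals $e^{s\zeta}$ for some $s$ with $e^s=\lambda$. The polynomial bound gives $\operatorname{Re}(s\zeta)\le0$ for all $\zeta\in\mathcal K$. By (17) and duality, $s=-t(1+ic)$ with $t\ge0$ and $c\in J$. ∎

### 5.3. The spirals

Let $\rho<|\lambda|<1$, and let $s=-t(1+ic)$ be a logarithm of $\lambda$, with $t>0$ and $c\in\mathbb R$. Put
$$w_v=g(v)+8n_0+iv,\qquad b_s(v)=|e^{sw_v}|^2\varpi(w_v).$$
By (16),
$$\log\frac{b_s(v')}{b_s(v)}=-2t\big(g(v')-g(v)-c(v'-v)\big)+O(\log(2+|v'-v|)).\tag{18}$$
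Since $\operatorname{Re}s<0$, (15) and (16) also show that for fixed $n\geq4n_0$ and every measurable $1$-periodic function $q$,
$$\int_{\Omega_n}|qe^{sw}|^2\varpi\,dA\asymp\|q\|_s^2:=\int_{\mathbb R}\int_0^1|q(x+iv)|^2\,dx\;b_s(v)\,dv.\tag{19}$$
This remains true with an extra factor $\ell(w)^2$ on the left.

**Lemma 9.** *If $W-\lambda$ is invertible, then $c\notin J$. If it is Fredholm, then $c\notin J_+\cup J_-$.*

*Proof.* Put $b_k=b_s(k)$ for $k\in\mathbb Z$. The ratios $b_{k+1}/b_k$ are bounded above and away from zero. We use the classical description of the shift $(r_k)\mapsto(r_{k+1})$ on $\ell^2(\mathbb Z,b)$ [R, Shi]. Its spectrum consists of the $\mu$ for which $|\mu|^{-2}$ is a limit of $(b_{k'}/b_k)^{1/(k'-k)}$ as $k'-k\to\infty$. Its essential spectrum is the union of those of its two unilateral halves, and is obtained by also requiring $k,k'\to+\infty$ or $k,k'\to-\infty$.

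By (18), the operator $(\nabla r)_k=r_{k+1}-r_k$ is therefore invertible exactly when $c\notin J$. It is Fredholm exactly when $c\notin J_+\cup J_-$.

The kernel of $\nabla$ contains only constants. If it is nonzero, then $e^{sw}\in Z_n$ by (19), and $\lambda$ is an eigenvalue of $W$ by Lemma 7(b). So it suffices to prove
$$\operatorname{codim}\operatorname{ran}\nabla\le\operatorname{codim}\operatorname{ran}(W-\lambda).\tag{20}$$

Fix $\chi\in C_c^\infty(\frac12,1)$ with integral $1$. For $r\in\ell^2(\mathbb Z,b)$, put
$$\chi_r(v)=\sum_kr_k\chi(v-k),\qquad\vartheta=\tfrac i2\,\chi_r(\operatorname{Im}h)\,|h'|^2e^{sh}.$$
Then $|\varphi'|^2\,\vartheta\circ\varphi=\lambda\vartheta$. By the Schwarz–Pick lemma, $|\lambda y\vartheta|\le|W(y\vartheta)|$. On $U_n$, Koebe's theorem gives $y|h'|\le C\,\ell\circ h$. So (19) and Lemma 7(a) show that $y\vartheta\in\mathcal L$.

For a smooth strictly subharmonic $\phi$ on a plane domain, Hörmander's theorem [H] solves $\bar\partial u=\vartheta$ with
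$$\int|u|^2e^{-\phi}\le\int|\vartheta|^2e^{-\phi}/\phi_{z\bar z}.$$
Take $\phi=-\gamma\log\delta$, for which $\phi_{z\bar z}=\gamma/(4y^2)$. The minimal solution $u_r\in\mathcal L$ is smooth and depends linearly on $r$. Since $\bar\partial(Wu_r)=\lambda\vartheta$, we have $(W-\lambda)u_r\in\mathcal B$.

Suppose $(W-\lambda)u_r=(W-\lambda)f$ for some $f\in\mathcal B$. Then $q=e^{-sw}(\tilde u_r-\tilde f)$ extends to a $1$-periodic function on $\mathbb C$. It satisfies $\|q\|_s<\infty$ and $\bar\partial q=\frac i2\chi_r(\operatorname{Im}w)$. Its mean $q_0(v)=\int_0^1q(x+iv)\,dx$ therefore satisfies $q_0'=\chi_r$.

Thus $q_0$ is constant on each interval $[k,k+\frac12]$. The sequence $(q_0(k))$ lies in $\ell^2(\mathbb Z,b)$, and $\nabla$ maps it to $r$. This proves (20). ∎

**Lemma 10.** *If no logarithm of $\lambda$ has $c\in J_+\cup J_-$, then $W-\lambda$ is Fredholm.*

*Proof.* Let $\mathcal M$ be the space of $1$-periodic functions with $\|q\|_s<\infty$. Write $q=\sum_{l\in\mathbb Z}q_l(\operatorname{Im}w)e^{2\pi ilw}$. Then
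$$\|q\|_s^2=\sum_l\int|q_l|^2\,b_{s+2\pi il}\,dv,$$
and $\bar\partial$ acts on each $q_l$ as $\frac i2\frac d{dv}$.

By (18) and the hypothesis, on each half-line each weight $b=b_{s+2\pi il}$ satisfies
$$(b(v')/b(v))^{\pm1}\le Ce^{-\varepsilon(v'-v)}\qquad(v'>v)$$
for one choice of sign and some $\varepsilon>0$. Integrate from the end at which $b$ is larger. By Young's convolution inequality, every element of $L^2(b)$ then has a primitive in $L^2(b)$ on that half-line. The primitives on the two half-lines match at $0$ under one linear condition.

For large $|l|$, the weight $b_{s+2\pi il}=b_se^{-4\pi lv}$ satisfies this estimate on the whole line, uniformly in $l$. For these $l$, primitives exist with uniform bounds and no condition, and nonzero constants are not in $L^2(b)$. Hence $\bar\partial$ on $\mathcal M$, with its maximal domain, has finite-dimensional kernel and range of finite codimension.

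The map $f\mapsto e^{-sw}\tilde f$ embeds $\ker(W-\lambda)$ in this kernel. It remains to treat the range.

Choose an integer $n_1>6n_0$ and a smooth function $\eta:\mathbb C\to[0,1]$ with bounded gradient, equal to $0$ on $\{\ell\le6n_0\}$ and to $1$ on $\{\ell\ge n_1\}$. For $f\in\mathcal B$, define the locally finite sums
$$F(w)=\sum_{k\ge0}\lambda^k(\eta\tilde f)(w-k-1),\qquad p_f(w)=\lambda^{-1}\sum_{k\in\mathbb Z}e^{-s(w-k)}(\tilde f\,\bar\partial\eta)(w-k).$$
Since $|\lambda|<1$, (16) gives $F\in L^2(\Omega_{n_1},\varpi\,dA)$. Since $\bar\partial\eta$ vanishes outside $\{6n_0\le\ell\le n_1\}$, we have $p_f\in\mathcal M$. On $\Omega_{n_1}$,
$$F(w+1)-\lambda F(w)=\tilde f(w),\qquad\bar\partial F=e^{sw}p_f.$$
For $f$ in a subspace of finite codimension, $p_f=\bar\partial q$ with $q\in\mathcal M$. Then $F-qe^{sw}$ lies in $Z_{n_1}$ and solves the same difference equation. By Lemma 7(b), $f\in\operatorname{ran}(W-\lambda)$. ∎

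Lemmas 6, 8, 9 and 10 prove both formulas of (II) in the annulus $\rho<|\lambda|<1$. By Lemma 8, the only possible spectral point with $|\lambda|\ge1$ is $1$. It lies in $\sigma_e$ as a limit of points of the spirals, and so does $0$ when $\rho=0$. When $\rho>0$, Proposition 3 gives $B_\rho\subset\sigma_e$. This completes the proof of the Theorem. ∎

## References

[BP] I. N. Baker, Ch. Pommerenke, *On the iteration of analytic functions in a halfplane II*, J. London Math. Soc. (2) 20 (1979).

[B] P. S. Bourdon, *Spectra of composition operators with symbols in $\mathcal S(2)$*, arXiv:1401.2680.

[CP] I. Chalendar, J. R. Partington, *Composition operators on function spaces on the halfplane: spectra and semigroups*, arXiv:2204.05894.

[CL] C. Chicone, Y. Latushkin, *Evolution Semigroups in Dynamical Systems and Differential Equations*, AMS, 1999.

[C] C. C. Cowen, *Composition operators on $H^2$*, J. Operator Theory 9 (1983).

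[CM1] C. C. Cowen, B. D. MacCluer, *Spectra of some composition operators*, J. Funct. Anal. 125 (1994).

[CM2] C. C. Cowen, B. D. MacCluer, *Composition Operators on Spaces of Analytic Functions*, CRC Press, 1995.

[EJ] S. Elliott, M. T. Jury, *Composition operators on Hardy spaces of a half-plane*, Bull. London Math. Soc. 44 (2012).

[EW] S. Elliott, A. Wynn, *Composition operators on weighted Bergman spaces of a half plane*, arXiv:0910.0408.

[GM] E. Gallardo-Gutiérrez, V. Matache, *Conjectures on spectra of composition operators and related issues*, Adv. Math. 322 (2017).

[GZ] Y.-X. Gao, Z.-H. Zhou, *Spectra of generators of hyperbolic composition and weighted composition semigroups*, arXiv:2605.22048.

[GG] C. Gómez-Cabello, F. J. González-Doña, *On frequencies of parabolic Koenigs domains*, arXiv:2507.08514.

[G] U. Gül, *Essential spectra of quasi-parabolic composition operators on Hardy spaces of analytic functions*, arXiv:1002.4640.

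[Ho] G. Hoever, *A note on the spectra of certain composition operators on Hardy spaces*, J. Operator Theory 39 (1998).

[H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).

[K] H. Kamowitz, *The spectra of composition operators on $H^p$*, J. Funct. Anal. 18 (1975).

[M] V. Matache, *Invertible and normal composition operators on the Hilbert Hardy space of a half-plane*, Concr. Oper. 3 (2016).

[RRS] V. Rabinovich, S. Roch, B. Silbermann, *Limit Operators and Their Applications in Operator Theory*, Birkhäuser, 2004.

[R] W. C. Ridge, *Approximate point spectrum of a weighted shift*, Trans. Amer. Math. Soc. 147 (1970).

[S] R. Schroderus, *Spectra of linear fractional composition operators on the Hardy and weighted Bergman spaces of the half-plane*, arXiv:1605.01859.

[Sh] J. H. Shapiro, *The essential norm of a composition operator*, Ann. of Math. 125 (1987).

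[Shi] A. L. Shields, *Weighted shift operators and analytic function theory*, in Topics in Operator Theory, AMS, 1974.
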